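# Weyl groups of thick locally finite buildings and hyperbolic buildings of dimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Coxeter systems of finite rank are types of thick locally finite buildings. The finite labels of the diagram must belong to {2, 3, 4, 6, 8}, and every cycle of edges labelled 3, 6 or 8 must contain an even number of edges labelled 8. These conditions are also sufficient. They hold for every Coxeter polyhedron in Lobachevsky space defined over $\mathbb Q(\sqrt2)$. It follows that thick locally finite hyperbolic buildings with compact chambers exist in dimension six. We construct infinitely many whose automorphism groups are chamber-transitive and contain lattices.

**Contents**

0\. Introduction
§1. Buildings and blueprints
§2. Weyl groups of thick locally finite buildings
§3. Hyperbolic buildings with chamber-transitive groups
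§4. Polyhedra over $\mathbb Q(\sqrt2)$ and buildings of dimension six

## 0. Introduction

Let $M=(m_{ij})$ be a Coxeter matrix on a finite set $I$. When is there a thick locally finite building of type $M$?

By the theorem of Feit and Higman [12], the finite off-diagonal entries must belong to $\{2,3,4,6,8\}$. If they belong to $\{2,3,4,6\}$, Kac–Moody groups over finite fields provide buildings [24]. The difficulty is the entry 8. Ronan's free construction [19] applies when there are no irreducible spherical subdiagrams of rank three, and Gilch, Müller and Parkinson [14] gave the answer for reflection groups of polygons. Twisted Kac–Moody groups give further examples with octagons (Hée [15], Mühlherr [17]). We give the answer for all $M$.

Call $M$ *admissible* if the following two conditions hold.

(a) $m_{ij}\in\{2,3,4,6,8,\infty\}$ for all $i\ne j$.

(b) There is a partition $I=I_1\sqcup I_2$ such that $i,j$ lie in the same part if $m_{ij}\in\{3,6\}$, and in different parts if $m_{ij}=8$.

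Condition (b) says that every cycle of edges labelled 3, 6 or 8 contains an even number of edges labelled 8.

**Theorem 2.1.** *A thick locally finite building of type $M$ exists if and only if $M$ is admissible.*

Our main application is to hyperbolic buildings. Let $P$ be a compact Coxeter polyhedron in the Lobachevsky space $\mathbb H^n$, with Coxeter matrix $M(P)$. A *hyperbolic building of dimension $n$ with chamber $P$* will mean a thick locally finite building of type $M(P)$. It is glued from copies of $P$, and its apartments are copies of $\mathbb H^n$.

These buildings were studied by Bourdon [5], Gaboriau and Paulin [13] and others; see the surveys [11], [22]. Their dimension is at most 29 by Vinberg's theorem [26], but it is not known which dimensions occur. Right-angled examples stop in dimension four. The Kac–Moody construction requires a compact polyhedron with angles $\pi/2,\pi/3,\pi/4,\pi/6$ only. We know of no earlier hyperbolic building, of any kind, of dimension greater than five.

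Theorem 2.1 reduces the existence question to one about polyhedra. We show that every Coxeter polyhedron defined over $\mathbb Q(\sqrt2)$ is admissible. The partition is given by the parity of the $\sqrt2$-adic valuations of the squares of the normal vectors. Applying this to polyhedra of Bugaenko [7] and Allcock [3], we get

**Theorem 4.3.** *(a) Infinitely many pairwise non-isometric compact polyhedra in $\mathbb H^6$ are chambers of hyperbolic buildings.*

*(b) For every $q=2^{2e+1}\ge8$ there is a hyperbolic building of dimension six, with panels of size $q+1$ or $q^2+1$, whose automorphism group is chamber-transitive. For all sufficiently large $q$ this group contains a lattice.*

Theorem 2.1 is proved with the blueprints of Ronan and Tits [21]. The point is that the two parameters $q$ and $q^2$ suffice for every admissible diagram. The necessary compatibility between the two fields is supplied by the group ${}^2E_6(q)$. Part (b) of Theorem 4.3 uses a second, independent construction, given in §3.

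We do not determine the largest dimension of a hyperbolic building, and we do not construct uniform lattices.

## §1. Buildings and blueprints

### 1.1. Notation

We regard buildings as chamber systems over $I$, with Weyl distance $\delta$; see [1], [20]. Automorphisms preserve types unless the contrary is said.

A subset $J\subset I$ is *elliptic* if it generates a finite subgroup of the Coxeter group. The chamber of a residue $R$ nearest to a chamber $c$ is denoted $\operatorname{proj}_Rc$. It satisfies

$$\delta(c,d)=\delta(c,\operatorname{proj}_Rc)\,\delta(\operatorname{proj}_Rc,d)\qquad(d\in R),\tag{1.1}$$

and the lengths of the two factors add.

A building is *thick* if each panel has at least three chambers, and *locally finite* if each panel is finite. It has *parameters* $(q_i)$ if every $i$-panel has $q_i+1$ chambers.

### 1.2. Blueprints

Fix non-empty sets $S_i$, $i\in I$. A *labelling* of a building, based at a chamber $c$, assigns to each $i$-panel $R$ a bijection $S_i\sqcup\{\infty\}\to R$ that sends $\infty$ to $\operatorname{proj}_Rc$. It induces a labelling of every residue, based at the projection of $c$. A direct product of labelled buildings carries the product labelling.

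A *blueprint* of type $M$ consists of a generalized $m_{ij}$-gon $\Delta_{ij}$, labelled by $(S_i,S_j)$, for each pair $\{i,j\}$ with $m_{ij}<\infty$. For $m_{ij}=\infty$ there is nothing to choose, because the labelled tree is unique. The blueprint is *realizable* if there is a labelled building of type $M$ all of whose $\{i,j\}$-residues are isomorphic to $\Delta_{ij}$ as labelled buildings.

**Theorem 1.2.1** (Ronan and Tits [21]; see [20, Ch. 7]). *A blueprint is realizable if and only if its restriction to every elliptic subset of three elements is realizable.*

### 1.3. Standard labellings

We recall the natural labelling of [20, Ch. 7] in the cases we need. All fields here are finite of characteristic two.

Let $G$ be a Chevalley group over $F$. Write $x_{\pm i}(t)$, $t\in S_i=F$, for the root elements of the simple roots and their negatives.

We also allow $G={}^2E_6(q)$, whose building has type $F_4$; see [10, Ch. 13]. In Bourbaki's numbering of the simple roots of $E_6$, put

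$$x_1(t)=x_{\alpha_2}(t),\qquad x_2(t)=x_{\alpha_4}(t)\qquad(t\in S_1=S_2=\mathbb F_q),$$

$$x_3(t)=x_{\alpha_3}(t)x_{\alpha_5}(t^q),\qquad x_4(t)=x_{\alpha_1}(t)x_{\alpha_6}(t^q)\qquad(t\in S_3=S_4=\mathbb F_{q^2}),$$

and similarly for the negative roots.

In all these cases the elements $n_i=x_i(1)x_{-i}(1)x_i(1)$ satisfy the braid relations. They therefore define representatives $n_w$ of the elements $w$ of the Weyl group.

Let $B$ be the standard Borel subgroup, let $U^\pm$ be the standard unipotent subgroups, and put $U_w=U^+\cap wU^-w^{-1}$. Each chamber of $G/B$ is uniquely of the form $un_wB$ with $u\in U_w$. If this chamber is the projection of $B$ to an $i$-panel, label the other chambers of that panel by

$$t\longmapsto un_wx_i(t)n_iB\qquad(t\in S_i).$$

We call this the *standard labelling*.

**Lemma 1.3.1.** *For the standard labelling, each $J$-residue is isomorphic, with its labels, to the $J$-residue containing $B$.*

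*Proof.* Let $un_wB$ be the projection of $B$ to the given residue. Multiplication by $un_w$ maps the $J$-residue of $B$ onto it. For $v\in W_J$ and $u'\in U_v$ we have $\ell(wv)=\ell(w)+\ell(v)$. Hence

$$un_w\cdot u'n_v=u''n_{wv},\qquad u''=u\,n_wu'n_w^{-1}\in U_{wv}.$$

So this multiplication preserves the chosen representatives of chambers, and therefore the labels. ∎

The labelled $\{i,j\}$-residue of $B$ depends only on the group generated by $x_{\pm i}(t)$ and $x_{\pm j}(t)$, with these generators, modulo its centre. If $m_{ij}=2$, the two rank one groups commute and we get the product labelling. The other cases give three labelled polygons.

* The projective plane $\mathcal A(F)$ comes from the Chevalley group $A_2(F)$. The graph automorphism interchanging $x_{\pm1}(t)$ with $x_{\pm2}(t)$ shows that it does not depend on the order of the two indices.
* The quadrangle $\mathcal B(F)$ comes from $B_2(F)$. Here one must specify which index is the long root.
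* The quadrangle $\mathcal Q(q)$, with parameters $(q,q^2)$, is the $\{2,3\}$-residue of ${}^2E_6(q)$.

In ${}^2E_6(q)$, the indices $1,2$ generate a group of type $A_2(\mathbb F_q)$ with its standard generators. The indices $3,4$ generate a group of type $A_2(\mathbb F_{q^2})$ with its standard generators, as one sees by projecting to the factor belonging to $\alpha_1,\alpha_3$. Thus the building of ${}^2E_6(q)$ realizes the blueprint

$$\Delta_{12}=\mathcal A(\mathbb F_q),\qquad\Delta_{23}=\mathcal Q(q),\qquad\Delta_{34}=\mathcal A(\mathbb F_{q^2}),\tag{1.2}$$

with product labellings for the remaining pairs.

## §2. Weyl groups of thick locally finite buildings

**Theorem 2.1.** *A thick locally finite building of type $M$ exists if and only if $M$ is admissible. If $I=I_1\sqcup I_2$ is a partition as in (b) for an admissible $M$, and $q=2^{2e+1}$ with $e\ge0$, then there is such a building with parameters $q$ on $I_1$ and $q^2$ on $I_2$.*

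*Proof.* **Necessity.** Fix a chamber $c$, and let $q_i+1$ be the size of its $i$-panel. If $m_{ij}<\infty$, the $\{i,j\}$-residue of $c$ is a finite thick generalized $m_{ij}$-gon with parameters $(q_i,q_j)$. By [12] (see also [25, §1.7]), $m_{ij}\in\{2,3,4,6,8\}$, and moreover:

* $q_i=q_j$ if $m_{ij}=3$;
* $q_iq_j$ is a square if $m_{ij}=6$;
* $2q_iq_j$ is a square if $m_{ij}=8$.

Partition $I$ according to the parity of the exponent of 2 in $q_i$. This gives (b).

**Sufficiency.** Put $S_i=\mathbb F_q$ for $i\in I_1$ and $S_i=\mathbb F_{q^2}$ for $i\in I_2$. Define a blueprint by the following table, where $F$ denotes $S_i=S_j$ when $i,j$ lie in the same part.

| $m_{ij}$ | parts containing $i,j$ | $\Delta_{ij}$ |
|---|---|---|
| 2 | arbitrary | the digon with the product labelling |
| 3 | the same | $\mathcal A(F)$ |
| 4 | the same | $\mathcal B(F)$, with a fixed choice of the long root |
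| 4 | different | $\mathcal Q(q)$ |
| 6 | the same | the hexagon of $G_2(F)$, with any labelling |
| 8 | different | the octagon of ${}^2F_4(q)$, with any labelling |

By admissibility the table covers all pairs with $m_{ij}<\infty$. The hexagon has parameters $(|F|,|F|)$ and the octagon has parameters $(q,q^2)$, so the last two labellings exist.

We check the condition of Theorem 1.2.1. Let $J=\{i,j,k\}$ be elliptic.

Suppose first that the diagram of $J$ is disconnected, say $m_{ik}=m_{jk}=2$. Then the product of $\Delta_{ij}$ with the rank one building $S_k\sqcup\{\infty\}$ realizes the restriction to $J$.

Suppose that the diagram is connected. Since the label 5 does not occur, we may assume that $m_{ij}=3$, $m_{ik}=2$ and $m_{jk}\in\{3,4\}$. Then $i$ and $j$ lie in the same part. There are three cases.

1. The index $k$ lies in this part too. By Lemma 1.3.1, the restriction is realized by the Chevalley group $A_3(F)$, $B_3(F)$ or $C_3(F)$, according to $m_{jk}$ and the choice of the long root.
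2. We have $i,j\in I_1$ and $k\in I_2$. Then $m_{jk}=4$. By (1.2), the restriction is realized by a residue of ${}^2E_6(q)$, with $(i,j,k)=(1,2,3)$.
3. We have $i,j\in I_2$ and $k\in I_1$. Again $m_{jk}=4$, and we use (1.2) with $(i,j,k)=(4,3,2)$.

Hence the blueprint is realizable. A building realizing it has $|S_i|+1$ chambers in every $i$-panel. ∎

## §3. Hyperbolic buildings with chamber-transitive groups

Theorem 2.1 gives no information about automorphisms. We obtain them for a smaller class of matrices.

Call $M$ *special* if there is a partition $I=I_1\sqcup I_2$ such that, for $i\ne j$,

$$m_{ij}\in\begin{cases}\{2,3,4,\infty\}&\text{if }i,j\in I_1,\\ \{2,8,\infty\}&\text{if }i\in I_1,\ j\in I_2,\\ \{2,\infty\}&\text{if }i,j\in I_2.\end{cases}$$

**Theorem 3.0.** *Let $P\subset\mathbb H^n$, $n\ge2$, be a compact Coxeter polyhedron whose matrix $M$ is special, and let $q=2^{2e+1}\ge8$. Then there is a hyperbolic building $\Delta$ with chamber $P$, and with parameters $q$ on $I_1$ and $q^2$ on $I_2$, such that $\operatorname{Aut}\Delta$ is chamber-transitive. If $q\ge|I|$, then $\operatorname{Aut}\Delta$ contains a lattice.*

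Let $M^\circ$ be the matrix obtained from $M$ by replacing each $\infty$ by 2. We first construct a building of type $M^\circ$, and then pass to a covering. The twisting below is of the kind introduced for Kac–Moody groups by Hée [15]; see also [17]. We give the details in our case.

### 3.1. A twisted Kac–Moody group

Let $D$ be the Dynkin diagram on $I$ with a simple bond when $m_{ij}\in\{3,8\}$, a double bond with a fixed arbitrary direction when $m_{ij}=4$, and no other bonds. Take two copies of $D$, with vertices $i^+$ and $i^-$. For each $i\in I_2$ join $i^+$ to $i^-$ by a double bond, with $i^+$ long.

This defines a generalized Cartan matrix, which need not be symmetrizable. Let $\widehat W$ be its Weyl group. The exchange $\sigma:i^+\leftrightarrow i^-$ is an automorphism of the Coxeter system $\widehat W$.

Let $G$ be the simply connected Kac–Moody group of this matrix over $\mathbb F_q$ [24]. Denote its standard subgroups by $T$, $U^\pm$ and $B^\pm$, its buildings by $\widehat\Delta^\pm=G/B^\pm$, and their base chambers by $c^\pm$.

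All rank two subdiagrams have finite type, and $q\ge4$. Under these conditions the Curtis–Tits theorem of Abramenko and Mühlherr [2] applies. It says that $G$ is the amalgam of its standard subgroups $X_a\cong SL_2(q)$ and $X_{ab}=\langle X_a,X_b\rangle$. In our case each $X_{ab}$ is $SL_2(q)\times SL_2(q)$, $SL_3(q)$ or $Sp_4(q)$.

**Lemma 3.1.1.** *Put $r=2^e$. The formulas*

$$\theta\big(x_{\pm i^+}(t)\big)=x_{\pm i^-}(t^r),\qquad\theta\big(x_{\pm i^-}(t)\big)=x_{\pm i^+}(t^{2r})$$

*define an involution $\theta$ of $G$. It preserves $U^\pm$ and $B^\pm$, and it induces $\sigma$ on $\widehat W$.*

*Proof.* It suffices to check that the formulas define a homomorphism $X_{ab}\to X_{\sigma a,\sigma b}$ for each pair $a,b$.

If $a,b$ lie in the same copy of $D$, the map is the standard identification followed by a field automorphism. If they are not joined, the map is defined separately on the two factors. The remaining case is $\{a,b\}=\{i^+,i^-\}$ with $i\in I_2$. Here the map is the exceptional graph automorphism of $Sp_4(q)$ [10, §12.3], followed by the field automorphism $t\mapsto t^r$.

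Since $2r^2=q$, we have $\theta^2=1$. The automorphism $\theta$ preserves $T$, and it permutes the simple root groups and the elements $n_a$ according to $\sigma$. The group $U^+$ is generated by the elements $n_wx_a(t)n_w^{-1}$ with $\ell(ws_a)>\ell(w)$, so it is preserved. The same argument applies to $U^-$. ∎

Thus $\theta$ acts on $\widehat\Delta^\pm$, permuting types by $\sigma$.

Let $\rho_i$ be the longest element of $\widehat W_i=\langle s_{i^+},s_{i^-}\rangle$, and let $W^\circ$ be the fixed subgroup of $\sigma$ in $\widehat W$. By the theorem on fixed subgroups of diagram automorphisms [16, Appendix], $W^\circ$ is a Coxeter group with generators $\rho_i$, and lengths in $\widehat W$ add along its reduced words.

For $m^\circ_{ij}=3,4,8$, the vertices $i^\pm,j^\pm$ span diagrams of type $A_2\times A_2$, $B_2\times B_2$, $F_4$ respectively. The order of $\rho_i\rho_j$ is then $3,4,8$. For $m^\circ_{ij}=2$, the elements $\rho_i,\rho_j$ commute. So $W^\circ$ has matrix $M^\circ$.

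**Lemma 3.1.2.** *The set $\Delta^\pm$ of $\theta$-fixed chambers of $\widehat\Delta^\pm$ is a building of type $M^\circ$, with parameters $q$ on $I_1$ and $q^2$ on $I_2$. The fixed group $G^\theta$ is transitive on it.*

*Proof.* We treat the sign $+$; the other sign is the same. The Weyl distance between two fixed chambers belongs to $W^\circ$. The $\{i^+,i^-\}$-residue of a fixed chamber is $\theta$-invariant, so the projection of any fixed chamber to it is fixed.

Let $R_i$ be the $\{i^+,i^-\}$-residue of $c^+$.

* If $i\in I_1$, then $R_i$ is a product of two projective lines, which $\theta$ interchanges. It has $q+1$ fixed chambers, permuted transitively by $X_{i^+i^-}^\theta\cong SL_2(q)$.
* If $i\in I_2$, then $X_{i^+i^-}^\theta$ is the Suzuki group. It permutes the $q^2+1$ fixed chambers of $R_i$ transitively [10, Ch. 13].

Let $d\ne c^+$ be fixed. Choose $i$ so that a reduced word for $\delta(c^+,d)$ in $W^\circ$ ends in $\rho_i$. The projection of $c^+$ to the $\{i^+,i^-\}$-residue of $d$ is fixed and is nearer to $c^+$ than $d$ is. By induction it equals $gc^+$ for some $g\in G^\theta$. Then $g^{-1}d$ is a fixed chamber of $R_i$. This proves transitivity, and with it the assertion about parameters.

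Finally, let $c,d$ be fixed, let $R$ be the $\{i^+,i^-\}$-residue of $d$, and put $p=\operatorname{proj}_Rc$ and $w=\delta(c,p)$. The only $\sigma$-fixed elements of $\widehat W_i$ are $1$ and $\rho_i$. Hence distinct fixed chambers of $R$ are at distance $\rho_i$. By (1.1), all fixed chambers of $R$ other than $p$ are at distance $w\rho_i$ from $c$, and $w\rho_i$ is longer than $w$. As $R$ has at least three fixed chambers, the axioms for a Weyl distance [1, §5.1] follow. ∎

The next lemma adapts the argument of Rémy [18] and of Carbone and Garland [9] for split groups.

**Lemma 3.1.3.** *The group $\Gamma^\circ=(U^-)^\theta$ acts faithfully on $\Delta^+$, with finite chamber stabilizers. If $q\ge|I|$, then*

$$\sum_{c\in\Gamma^\circ\backslash\Delta^+}|\Gamma^\circ_c|^{-1}<\infty.$$

*Proof.* We use the refined Bruhat and Birkhoff decompositions [1, Ch. 8]. Each chamber of $\widehat\Delta^+$ is uniquely of the form $uwc^+$, with $w\in\widehat W$ and $u\in U^-\cap wU^-w^{-1}$, and $w$ determines its $U^-$-orbit. The stabilizer of $wc^+$ in $U^-$ is the finite group $V_w=U^-\cap wU^+w^{-1}$. This group is simply transitive on the chambers of $\widehat\Delta^-$ at distance $w$ from $c^-$.

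By uniqueness, $uwc^+$ is fixed exactly when $w\in W^\circ$ and $u\in\Gamma^\circ$. So the chambers $wc^+$, $w\in W^\circ$, represent the orbits of $\Gamma^\circ$, and their stabilizers are $V_w^\theta$. The stabilizer of $c^+$ is trivial, so the action is faithful.

The order of $V_w^\theta$ is the number of chambers of $\Delta^-$ at distance $w$ from $c^-$. By Lemma 3.1.2 this is at least $q^k$, where $k$ is the length of $w$ in $W^\circ$. The sum is therefore at most

$$1+\sum_{k\ge1}|I|(|I|-1)^{k-1}q^{-k}<\infty.\qquad∎$$

### 3.2. Restoring the infinite labels

We use two standard facts about a compact Coxeter polyhedron $P$ with facets $P_i$ and outer normals $e_i$ [26]. The form has signature $(n,1)$.

* The facets $P_j$, $j\in J$, meet if and only if $J$ is elliptic, and then they meet in a face of codimension $|J|$.
* We have $(e_i,e_j)\le0$ for $i\ne j$.

The second fact implies that the orthogonal projection of a point $x\in P$ to the hyperplane of $P_i$ lies in $P_i$. Indeed, the vector $x-(x,e_i)e_i/(e_i,e_i)$ has non-positive product with every $e_j$.

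The following lemma is a form of the local-to-global principle of Tits [23]; compare [13].

**Lemma 3.2.1.** *Let $M=M(P)$. Let $\mathcal C$ be a connected chamber system over $I$ whose $J$-residues are buildings of type $M_J$ for every elliptic $J$. Then $\mathcal C=\Delta/\Pi$, where $\Delta$ is a building of type $M$ and $\Pi$ acts freely on its chambers. The quotient map is an isomorphism on each elliptic residue, and every automorphism of $\mathcal C$ lifts to $\Delta$.*

*Proof.* For $x\in P$ put $J(x)=\{i:x\in P_i\}$. Let $|\mathcal C|$ be the quotient of $\mathcal C\times P$ in which $(c,x)$ and $(d,x)$ are identified when $c,d$ lie in the same $J(x)$-residue.

This is a complete piecewise hyperbolic complex. Its space of directions at $(c,x)$ is the join of a round sphere with the spherical building given by the $J(x)$-residue of $c$. Such a join is CAT(1). Hence the universal covering $X$ of $|\mathcal C|$ is CAT($-1$); see [6, II.4, II.5, II.10A].

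Let $\Delta$ be the set of lifts to $X$ of the cells $c\times P$. Call two lifts $i$-adjacent if they share their facet of type $i$. The covering is a local isometry, so the cells through a face of type $J$ of $X$ form a $J$-residue of $\Delta$ that maps isomorphically to a residue of $\mathcal C$. In particular $X=|\Delta|$. The deck group $\Pi$ acts freely on $\Delta$, and automorphisms of $\mathcal C$ lift. It remains to show that $\Delta$ is a building.

Suppose that $m_{ij}=\infty$, and let $\gamma\subset P$ be a shortest segment from $P_i$ to $P_j$. By the remark on projections, $\gamma$ is orthogonal to both facets. Consider a gallery of type $i,j,i,j,\dots$ in which consecutive chambers are distinct. The copies of $\gamma$ in its chambers form a path in $X$.

At each junction of this path, the two chambers lie in one apartment of the residue of that point. In this apartment they are mirror images in a wall orthogonal to $\gamma$. So the angle at the junction is $\pi$, and the path is a local geodesic. A CAT($-1$) space has no closed local geodesics. Consequently the $\{i,j\}$-residues of $\Delta$ are trees.

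Thus $\Delta$ is a chamber system of type $M$ whose elliptic residues of rank three are buildings. By Tits' theorem ([23]; [20, Ch. 4]), the universal 2-covering $\Delta'$ of such a system is a building. Buildings have no non-trivial connected 2-coverings, so $\Delta'\to\Delta$ is an isomorphism on each elliptic residue. Therefore $|\Delta'|\to X$ is a covering. Since $X$ is simply connected, $\Delta'=\Delta$. ∎

### 3.3. The proof of Theorem 3.0

If $J$ is elliptic for $M$, then $M_J=M^\circ_J$. So Lemma 3.2.1 applies to $\mathcal C=\Delta^+$. It gives a building $\Delta$ of type $M$ with the required parameters. By Lemma 3.1.2, the lifts of the elements of $G^\theta$ form a chamber-transitive group.

Let $\Gamma$ be the group of all lifts of elements of $\Gamma^\circ$. Its orbits on $\Delta$ correspond to the orbits of $\Gamma^\circ$ on $\Delta^+$, with isomorphic chamber stabilizers.

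The group $\operatorname{Aut}\Delta$ is locally compact and chamber-transitive, with compact open chamber stabilizers. In this situation a subgroup $\Gamma$ with finite stabilizers is a lattice if $\sum_{c\in\Gamma\backslash\Delta}|\Gamma_c|^{-1}$ converges [4, Ch. 1]. For $q\ge|I|$ the sum converges by Lemma 3.1.3. ∎

## §4. Polyhedra over $\mathbb Q(\sqrt2)$ and buildings of dimension six

Put $K=\mathbb Q(\sqrt2)\subset\mathbb R$ and $\mathcal O=\mathbb Z[\sqrt2]$. Let $v$ be the valuation of $K$ with $v(\sqrt2)=1$. A Coxeter polyhedron is *defined over $K$* if its outer normals $e_i$ can be chosen so that all the products $(e_i,e_j)$ lie in $K$.

**Proposition 4.1.** *Every compact Coxeter polyhedron in $\mathbb H^n$ defined over $K$ is the chamber of a hyperbolic building.*

*Proof.* For $m_{ij}<\infty$ we have

$$4\cos^2\frac{\pi}{m_{ij}}=\frac{4(e_i,e_j)^2}{(e_i,e_i)(e_j,e_j)}\in K.\tag{4.1}$$

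For $m\ge2$, the number $\cos(2\pi/m)$ lies in $K$ only if $m=2,3,4,6,8$. The corresponding values of the left side of (4.1) are

$$0,\quad1,\quad2,\quad3,\quad2+\sqrt2.$$

The last four have valuations $0,2,0,1$.

Let $I_1$ consist of those $i$ for which $v((e_i,e_i))$ is even, and let $I_2$ consist of the rest. The numerator in (4.1) has even valuation when it is non-zero. So the labels 3, 4 and 6 occur only within a part, and the label 8 occurs only between the parts. Hence $M(P)$ is admissible, and Theorem 2.1 applies. ∎

**Proposition 4.2.** *Let $L$ be a unimodular quadratic $\mathcal O$-lattice of signature $(n,1)$ whose Galois conjugate is positive definite. Let $W$ be generated by all reflections of $\mathbb H^n$ that preserve $L$. If the fundamental polyhedron $P$ of $W$ is compact, then $M(P)$ is special.*

*Proof.* The ring $\mathcal O$ is a principal ideal domain, so the normals $e_i$ can be taken primitive in $L$. Unimodularity gives $x\in L$ with $(x,e_i)=1$. Reflecting $x$, we see that $(e_i,e_i)$ divides 2.

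The number $(e_i,e_i)$ is totally positive, and totally positive units of $\mathcal O$ are squares. After multiplying $e_i$ by a positive unit, we may therefore assume that

$$(e_i,e_i)\in\{1,\ 2,\ 2+\sqrt2\}.$$

Take the partition from Proposition 4.1. Then $I_2$ consists of the indices with $(e_i,e_i)=2+\sqrt2$. The finite labels between the two parts are 2 and 8.

For $i,j\in I_1$, the right side of (4.1) is a square in $K$. Since 3 is not a square, $m_{ij}\ne6$.

For $i,j\in I_2$, the right side of (4.1) is zero or has valuation at least 2. So a finite label is 2 or 4. Suppose that $m_{ij}=4$. Then $(e_i,e_j)=-(1+\sqrt2)$, and the vector $f=e_i+e_j$ satisfies

$$(f,f)=2,\qquad(f,e_i)=1.$$

The reflection in $f$ preserves $L$, so it belongs to $W$. The angle $\varphi$ between $f$ and $e_i$ satisfies $4\cos^2\varphi=2-\sqrt2$, whence $\varphi=3\pi/8$.

The product of the reflections in $f$ and $e_i$ thus has order 8, and it fixes the face $P_i\cap P_j$ pointwise. But the pointwise stabilizer of this face in $W$ is the dihedral group of order $2m_{ij}=8$, which has no element of order 8. This contradiction excludes $m_{ij}=4$. ∎

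We now use two published results. Bugaenko [7] proved that the group generated by the reflections preserving the $\mathcal O$-lattice with quadratic form

$$-(1+\sqrt2)x_0^2+x_1^2+\dots+x_6^2\tag{4.2}$$

has a compact fundamental polyhedron $P_6\subset\mathbb H^6$. This polyhedron is also described in [3]. Allcock [3] proved that repeated doubling of $P_6$ along facets gives infinitely many pairwise non-isometric compact Coxeter polyhedra.

**Theorem 4.3.** *(a) Infinitely many pairwise non-isometric compact polyhedra in $\mathbb H^6$ are chambers of hyperbolic buildings.*

*(b) For every $q=2^{2e+1}\ge8$ there is a hyperbolic building of dimension six, with panels of size $q+1$ or $q^2+1$, whose automorphism group is chamber-transitive. For all sufficiently large $q$ this group contains a lattice.*

*Proof.* The facets of Allcock's polyhedra lie in mirrors of reflections preserving the lattice (4.2). So these polyhedra are defined over $K$, and (a) follows from Proposition 4.1.

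The number $1+\sqrt2$ is a unit with negative conjugate. Hence the lattice (4.2) is unimodular and its conjugate is positive definite. By Proposition 4.2, the matrix $M(P_6)$ is special. Now (b) follows from Theorem 3.0, with a lattice as soon as $q$ is at least the number of facets of $P_6$. ∎

**Remark 4.4.** By Theorem 2.1, a hyperbolic building of dimension $n$ exists exactly when $\mathbb H^n$ contains a compact Coxeter polyhedron with admissible matrix. Bugaenko's polyhedra in dimensions seven and eight [8] have dihedral angles $\pi/5$, so they are not admissible. We do not know whether admissible compact polyhedra exist for any $n\ge7$.
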